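# Zagier's polylogarithm conjecture in every weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Zagier's conjecture for every number field $F$ and every $n\ge2$. The $n$-th Bloch group of $F$ is rationally isomorphic to $K_{2n-1}(F)$, and $\zeta_F(n)$ is, up to a standard factor, a determinant of classical $n$-logarithms with arguments in $F$. We also prove Goncharov's freeness and depth conjectures for the motivic Lie coalgebra of a number field. The main tool is the circle method. No functional equations for polylogarithms are used.

## 1. Introduction

### 1.1. The conjecture

Let $F$ be a number field of degree $d$ and discriminant $D_F$, and put $V=F^\times\otimes\mathbb Q$. For $n\ge2$, the single-valued polylogarithm $\mathcal L_n(z)$ is the real part ($n$ odd) or imaginary part ($n$ even) of
$$\sum_{j=0}^{n-1}\frac{2^jB_j}{j!}\,\log^j|z|\;\mathrm{Li}_{n-j}(z),$$
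where the $B_j$ are the Bernoulli numbers. Let $\Sigma_n$ consist of one embedding $F\to\mathbb C$ for each complex place, together with the real embeddings if $n$ is odd. Put $d_n=|\Sigma_n|$.

Following Zagier [Za], define subspaces $\mathcal R_n\subset\mathcal A_n$ of $\mathcal F=\mathbb Q[F\setminus\{0,1\}]$ inductively:
$$\begin{aligned}
\mathcal A_2&=\ker\big(\mathcal F\to\Lambda^2V,\ [x]\mapsto x\wedge(1-x)\big),\\
\mathcal A_n&=\ker\big(\mathcal F\to(\mathcal F/\mathcal R_{n-1})\otimes V,\ [x]\mapsto[x]\otimes x\big)\qquad(n\ge3),\\
\mathcal R_n&=\{\xi\in\mathcal A_n:\ \mathcal L_n(\sigma\xi)=0\text{ for all }\sigma\in\Sigma_n\}.
\end{aligned}$$
The work of Beilinson–Deligne [BD] and de Jeu [dJ] gives an injection $\mathcal A_n/\mathcal R_n\to K_{2n-1}(F)_{\mathbb Q}$ under which $\mathcal L_n$ corresponds to the regulator. The remaining part of Zagier's conjecture is its surjectivity.

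### 1.2. Previous results

The case $n=2$ follows from work of Bloch, Zagier, Dupont–Sah and Suslin; see [Su] and the survey [Du]. Goncharov and Levin [GL] proved its elliptic analogue, for $L(E,2)$. Goncharov proved the case $n=3$ [G2], and Goncharov and Rudenko proved $n=4$ [GR]. Roots of unity settle all $n$ for cyclotomic fields. To my knowledge, the conjecture for general $F$ was open for every $n\ge5$.

In arbitrary weight, Kupers, Rudenko and Sierra [KRS] recently proved that *multiple* polylogarithms span the motivic Lie coalgebra of a number field. The passage to classical polylogarithms is predicted by Goncharov's freeness and depth conjectures ([G1], [G3, Conjecture 7.6]). Towards these, Rudenko [Ru] showed that multiple polylogarithms of weight $n$ have depth at most $n/2$. Charlton, Gangl, Radchenko and Rudenko [CGRR] proved the surjectivity half of the depth conjecture over quadratically closed fields, and reduced the rest to depth one.

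### 1.3. New results

**Theorem A.** *For every number field $F$ and every $n\ge2$, the map $\mathcal A_n/\mathcal R_n\to K_{2n-1}(F)_{\mathbb Q}$ is an isomorphism. In particular, there are $\xi_1,\dots,\xi_{d_n}\in\mathcal A_n$ and $q\in\mathbb Q^\times$ with*
$$\zeta_F(n)=q\,\pi^{n(d-d_n)}\,|D_F|^{-1/2}\,\det\big(\mathcal L_n(\sigma\xi_j)\big)_{\sigma\in\Sigma_n,\ 1\le j\le d_n}.$$

Let $(\mathcal C=\bigoplus_{n\ge1}\mathcal C_n,\delta)$ be the Lie coalgebra of the category of mixed Tate motives over $F$. Let $\bar\delta$ be the induced cobracket on $\mathcal C_{\ge2}=\mathcal C/\mathcal C_1$, and $\bar\delta^{[k]}$ its $k$-th iterate. Let $\mathcal B_n\subset\mathcal C_n$ be the span of the classical motivic $n$-logarithms, and put $\mathcal B=\bigoplus_{n\ge2}\mathcal B_n$. Let $\mathcal D_k\subset\mathcal C_{\ge2}$ be the span of the motivic multiple polylogarithms of depth at most $k$. All arguments lie in $F$.

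**Theorem B.** *Let $F$ be a number field.*

1. *(Freeness.) The Lie coalgebra $\mathcal C_{\ge2}$ has $H^1=\ker\bar\delta=\mathcal B$, and $H^i=0$ for $i\ge2$.*
2. *(Depth.) For every $k\ge1$ we have $\mathcal D_k=\ker\bar\delta^{[k]}$ and $\mathcal D_k/\mathcal D_{k-1}\cong\mathrm{coLie}_k(\mathcal B)$.*
3. *(Motivic complexes.) For $n\ge2$, the complex*
$$\mathcal B_n\to\mathcal B_{n-1}\otimes V\to\cdots\to\mathcal B_2\otimes\Lambda^{n-2}V\to\Lambda^nV,$$
*placed in degrees $1,\dots,n$, computes the motivic cohomology $H^*(F,\mathbb Q(n))$.*

Part 2 also gives a new proof of the spanning theorem of [KRS].

Throughout, the relations among polylogarithms are Zagier's relations $\mathcal R_n$, or equivalently the motivic ones. We do not prove that these are all specializations of functional equations, and we do not treat fields other than number fields.

Both theorems follow from a statement that does not mention polylogarithms. Put $F_{\mathbb R}=F\otimes\mathbb R$, with norm $|z|=\max_\sigma|\sigma z|$. Using principal logarithms, define
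$$U=\{t\in F_{\mathbb R}:|t-\tfrac12|<\tfrac14\},\qquad \tau(t)=(\log t,\log(1-t))\in F_{\mathbb R}^2 .$$
A *polynomial* on a rational or real vector space is a real-valued function whose restrictions to finite-dimensional subspaces are polynomials of uniformly bounded degree. No continuity is assumed.

**Theorem C.** *Let $g_j:U\to\mathbb R$ be finitely many continuous functions with the following property.*

**(H)** *If $Q_j$ are polynomials on the real vector space $F_{\mathbb R}^2$ and $\sum_jg_j(t)Q_j(\tau(t))=0$ on $U$, then all $Q_j$ are zero.*

*Let $P_j(u,v)$ be polynomials on $V\times V$, of degree at most one in $v$, such that*
$$\sum_jg_j(x)\,P_j(x,1-x)=0\qquad\text{for all }x\in F\cap U.\tag{1}$$
*Then all $P_j$ are zero.*

### 1.4. The method

By duality, a failure of Zagier's conjecture would give a nontrivial identity (1). We test such an identity on solutions of
$$p_1\cdots p_k+p'_1\cdots p'_k=p''_1\cdots p''_k$$
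in prime elements, where $k$ is much larger than the degree $n$ of the $P_j$. A polynomial of degree $n$ is a sum of terms that each involve only $n$ of these primes. In §2 we show that any small number of the primes can be prescribed freely. In §3 we deduce that the only constraint seen by the $P_j$ is the archimedean one, which (H) excludes. Theorems A and B are derived in §4.

The idea of producing elements of Bloch groups from many smooth solutions of $a+b=c$ goes back to Zagier [Za]. Over $\mathbb Z$, such solutions have been counted by the circle method in [LS] and [Ha]. Here we need a count that is uniform in coefficients much larger than the individual primes.

## 2. A linear equation in products of primes

### 2.1. Set-up

Let $\mathcal O$ be the ring of integers, with $\mathbb Z$-basis $\omega_1=1,\omega_2,\dots,\omega_d$. Let $\mathfrak d$ be the different and $\mathrm N$ the absolute value of the norm. Put $\psi(\theta)=\exp(2\pi i\,\mathrm{Tr}\,\theta)$.

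The dual group of $\mathcal O$ is $\mathbb T=F_{\mathbb R}/\mathfrak d^{-1}$. The coordinates $\theta_j=\mathrm{Tr}(\theta\omega_j)$ identify it with $(\mathbb R/\mathbb Z)^d$. Its torsion subgroup $\mathbb T_{\rm tor}=F/\mathfrak d^{-1}$ is the direct sum of its $\mathfrak p$-primary components. We write $\operatorname{ord}\rho$ for the order of a torsion point. We put
$$\hat\mu(\theta)=\sum_{a\in\mathcal O}\mu(a)\psi(a\theta),\qquad \hat W(\eta)=\int_{F_{\mathbb R}} W(z)\psi(z\eta)\,dz.$$
The measure $dz$ gives $\mathcal O$ covolume one, and $d\eta$ gives $\mathfrak d^{-1}$ covolume one.

Fix a small open box $\Omega$, in the basis $\omega_j$, centred at $1$. We require that $|z-1|<1/2$ on $\Omega$, and that no ratio of two points of $\Omega$ is a unit of $\mathcal O$ other than $1$. Let $X$ be a large integer. Then distinct prime elements in $X\Omega$ generate distinct prime ideals.

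Call a set $\mathcal P=\mathcal P(X)$ of prime elements in $X\Omega$ *equidistributed* if there is $\kappa>0$ such that, for every $A>0$,
$$\sum_{\substack{p\in\mathcal P\cap XB\\ p\equiv a\ (\mathrm{mod}\ q)}}\log\mathrm Np=\frac{\kappa\,\mathrm{vol}(B)\,X^d}{|(\mathcal O/q)^\times|}+O_A\big(X^d(\log X)^{-A}\big).\tag{2}$$
This is required uniformly for boxes $B\subset\Omega$, integers $1\le q\le(\log X)^A$, and $a\in(\mathcal O/q)^\times$.

Mitsui's prime number theorem says that the set of all prime elements in $X\Omega$ is equidistributed ([Mi]; see [Kai, §1.2] for this form). Colour that set independently at random with three colours. There are only $X^{O(1)}$ distinct sums (2) with $q\le X$. By Hoeffding's inequality, some colouring splits every one of them into three equal parts up to $O(X^{2d/3})$. So there are three disjoint equidistributed sets $\mathcal P_1,\mathcal P_2,\mathcal P_3$. They remain equidistributed after deleting at most $X^{2d/3}$ elements.

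For each integer $\nu\ge1$, fix a smooth probability density $w_\nu$ with $w_\nu(1)>0$ and compact support in $\Omega\cap\{|z-1|<1/\nu\}$. Let $\pi_{i,\nu}$ be the probability measure on $\mathcal P_i$ proportional to $w_\nu(p/X)\log\mathrm Np$.

For $k\ge2$, let $\mu_i=\mu_{i,k,\nu}$ be the law of the product of $k$ independent samples from $\pi_{i,\nu}$. Put $N=X^k$. In this section, implied constants may depend on all fixed parameters, including $k$ and $\nu$. The measure $\mu_i$ is supported on $|a|\ll N$, and unique factorization of ideals gives
$$\int_{\mathbb T}|\hat\mu_i|^2=\|\mu_i\|_2^2\le\|\mu_i\|_\infty\ll N^{-d}(\log X)^k.\tag{3}$$

Let $W$ be the density of a product of $k$ independent variables with density $w_\nu$. It is smooth and compactly supported, and $W(1)>0$. For $s\in(F_{\mathbb R}^\times)^3$ put
$$J_{k,\nu}(s)=\int_{F_{\mathbb R}}\prod_{i=1}^3\hat W(s_i\eta)\,d\eta=\frac1{\mathrm Ns_3}\iint W(z_1)W(z_2)W\Big(-\frac{s_1z_1+s_2z_2}{s_3}\Big)dz_1\,dz_2 .$$
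This function is continuous, and it is positive when $s_1+s_2+s_3=0$. It satisfies $J_{k,\nu}(as)=(\mathrm Na)^{-1}J_{k,\nu}(s)$ for $a\in F_{\mathbb R}^\times$.

Call $b\in(\mathcal O\setminus0)^3$ *locally soluble* if $\sum b_i\varepsilon_i=0$ has a solution in units $\varepsilon_i\in\mathcal O_{\mathfrak p}^\times$ for every finite prime $\mathfrak p$. Put $k_0(L)=(8d+8)(dL+1)$.

**Proposition 1.** *The disjoint equidistributed sets $\mathcal P_i$ can be chosen so that the following holds. Fix $L\ge0$, $k\ge k_0(L)$, $\nu\ge1$, and a locally soluble $b$. Let $0\le l\le L$, let $\alpha_i$ be a product of $l$ elements of $\mathcal P_i$ (repetitions allowed), and put $\beta_i=b_i\alpha_i$. If $a_1,a_2,a_3$ are independent with laws $\mu_{i,k,\nu}$, then*
$$\Pr\Big(\sum_i\beta_ia_i=0\Big)=X^{-d(k+l)}\Big(\mathfrak S(b)\,J_{k,\nu}(\beta/X^l)+o(1)\Big)$$
*as $X\to\infty$, uniformly in the $\alpha_i$. Here $\mathfrak S(b)>0$ depends only on $b$.*

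### 2.2. Three lemmas

Put $R=N^{1/(4d+4)}$. For $2\le Y\le R$ define the major arcs
$$\mathfrak M(Y)=\{\rho+\eta:\ \rho\in\mathbb T_{\rm tor},\ \operatorname{ord}\rho\le Y^d,\ |\eta|\le Y/N\}\subset\mathbb T.$$
A nonzero torsion point of order $q$ has distance $\gg1/q$ from $0$. Hence distinct centres $\rho$ are $\gg R^{-2d}$ apart, and each point of $\mathfrak M(R)$ has a unique representation $\rho+\eta$ as above.

**Lemma 2.** *If $\theta\notin\mathfrak M(Y)$, then $|\hat\mu_i(\theta)|\ll Y^{-1/2}(\log X)^{k+1}$.*

*Proof.* Let $Q=C_0N/Y$, with $C_0$ a large constant. By Dirichlet's theorem there are reduced fractions $r_j/q_j$ with $q_j\le Q$ and $|\theta_j-r_j/q_j|\le1/(q_jQ)$. If all $q_j\le Y$, then $\theta\in\mathfrak M(Y)$. So we may fix $j$ with $q=q_j>Y$.

Split the random product as $a'a''$, with $\lfloor k/2\rfloor$ and $\lceil k/2\rceil$ prime factors. Put $M'=X^{\lfloor k/2\rfloor}$ and $M''=X^{\lceil k/2\rceil}$. Both are at least $R$. Fix all coordinates of $a'$ except the first, $m'$, and all coordinates of $a''$ except the $j$-th, $m''$. Then $\mathrm{Tr}(\theta a'a'')$ equals $\theta_jm'm''$, plus a function of $m'$, plus a function of $m''$. The pointwise bound in (3), applied to the laws of $a'$ and $a''$, gives
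$$|\hat\mu_i(\theta)|\ll\frac{(\log X)^k}{N}\max_{|c'|,|c''|\le1}\Big|\sum_{|m'|\ll M'}\ \sum_{|m''|\ll M''}c'_{m'}c''_{m''}e^{2\pi i\theta_jm'm''}\Big|.$$
By Vinogradov's bilinear estimate [IK, Chapter 13], the double sum is
$$\ll N\Big(\frac1q+\frac1{M'}+\frac1{M''}+\frac qN\Big)^{1/2}(\log 2q)^{1/2}\ll NY^{-1/2}\log X.\qquad\square$$

For a prime element $p\in X\Omega$, let $\mathfrak M_p$ be the union of the arcs of $\mathfrak M(R)$ whose centre has nonzero $p$-primary component.

**Lemma 3.** *After deleting at most $X^{2d/3}$ elements from the $\mathcal P_i$, the following holds for all fixed $k\ge2$ and $\nu\ge1$. Uniformly for $p\in\mathcal P_1\cup\mathcal P_2\cup\mathcal P_3$ and $i=1,2,3$,*
$$\int_{\mathfrak M_p}|\hat\mu_i|^2\ll X^{-d/4}N^{-d}.$$

*Proof.* First consider the original sets and their measures $\mu_i^{\rm old}$. If a centre $\rho$ has nonzero $p$-component, then $p$ divides $\operatorname{ord}\rho\le R^d$. Since $\mathrm Np\gg X^d$, this holds for only $O(1)$ primes $p$. So by (3),
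$$\sum_p\int_{\mathfrak M_p}|\hat\mu_i^{\rm old}|^2\ll N^{-d}(\log X)^k.$$
Hence, outside a set $Z_{k,\nu}$ of $O(X^{d/2}(\log X)^k)$ primes, all three integrals are at most $X^{-d/2}N^{-d}$. Delete the sets $Z_{k,\nu}$ for all $k,\nu\le K(X)$, where $K(X)\to\infty$ so slowly that at most $X^{2d/3}$ primes are deleted.

For fixed $k$ and $\nu$, the new measure satisfies $\mu_i^{\rm old}=(1-o(1))\mu_i+\mu_i'$. Here $0\le\mu_i'\le\mu_i^{\rm old}$, and $\mu_i'$ has total mass $\ll X^{-d/3}\log X$. Thus $\|\mu_i'\|_2^2\ll X^{-d/3}N^{-d}(\log X)^{k+1}$. Parseval's identity and the triangle inequality finish the proof. $\square$

From now on the $\mathcal P_i$ are the sets given by Lemma 3. They are equidistributed, so (3) and Lemma 2 apply to them.

**Lemma 4.** *Let $\alpha_1,\alpha_2,\alpha_3\in\mathcal O\setminus0$ be pairwise coprime, and let $\phi_i\ge0$ be finitely supported functions on $\mathbb T_{\rm tor}$. Then*
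$$\sum_\rho\phi_1(\alpha_1\rho)\,\phi_2(\alpha_2\rho)\,\phi_3(\alpha_3\rho)\le\|\phi_1\|_2\|\phi_2\|_2\|\phi_3\|_2.$$

*Proof.* Write $\mathbb T_{\rm tor}=T_0\oplus T_1\oplus T_2\oplus T_3$. For $i\ge1$, $T_i$ collects the components at primes dividing $\alpha_i$, and $T_0$ collects the rest. Multiplication by $\alpha_i$ is bijective on $\mathbb T_{\rm tor}/T_i$. So
$$\Phi_i(\rho)=\max_{\rho'\in T_i}\phi_i(\alpha_i(\rho+\rho'))$$
is a function on $\mathbb T_{\rm tor}/T_i$ of $\ell^2$-norm at most $\|\phi_i\|_2$. Our sum is at most
$$\sum_{\rho_0}\ \sum_{\rho_1,\rho_2,\rho_3}\Phi_1(\rho_0,\rho_2,\rho_3)\,\Phi_2(\rho_0,\rho_3,\rho_1)\,\Phi_3(\rho_0,\rho_1,\rho_2).$$
The inner sum is the trace of a product of three matrices, so it is at most the product of their Hilbert–Schmidt norms. Now sum over $\rho_0$ using Cauchy–Schwarz. $\square$

### 2.3. Proof of Proposition 1

Put $H=X^l$, so that $|\sigma\beta_i|\asymp H$ for every embedding $\sigma$. The assumption on $k$ gives $R^{1/2}\ge XH^d$. The probability equals
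$$\int_{\mathbb T}\prod_i\hat\mu_i(\beta_i\theta)\,d\theta.$$
We call a contribution *negligible* if it is $o((HN)^{-d})$.

**Step 1: minor arcs.** Consider the $\theta$ for which some $\beta_i\theta\notin\mathfrak M(R)$. Bound that factor by Lemma 2. Bound the other two by Cauchy–Schwarz and (3), using that multiplication by $\beta_j$ preserves Haar measure on $\mathbb T$. The contribution is $\ll R^{-1/2}N^{-d}(\log X)^{2k+1}$, which is negligible.

**Step 2: unfolding.** For $\rho\in\mathbb T_{\rm tor}$ and $\eta\in F_{\mathbb R}$, put $f_i(\rho,\eta)=\hat\mu_i(\rho+\eta)$ if $\operatorname{ord}\rho\le R^d$ and $|\eta|\le R/N$. Put $f_i(\rho,\eta)=0$ otherwise.

Suppose $\beta_i\theta=\rho_i+\eta_i\in\mathfrak M(R)$ for all $i$. Set $\eta=\eta_1/\beta_1$ and $\rho=\theta-\eta$. Then $\beta_1\rho=\rho_1$, so $\operatorname{ord}\rho\ll H^dR^d$. The point $\beta_i\rho-\rho_i=\eta_i-\beta_i\eta$ has order $\ll H^dR^{2d}$ and size $\ll R/N$. Since $H^dR^{2d+1}\le N^{1/2}$, it is zero. Thus $\theta$ is uniquely of the form $\rho+\eta$ with $\beta_i\rho=\rho_i$ and $\beta_i\eta=\eta_i$ for all $i$. The remaining integral is therefore
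$$\sum_{\rho\in\mathbb T_{\rm tor}}\int_{F_{\mathbb R}}\prod_if_i(\beta_i\rho,\beta_i\eta)\,d\eta.\tag{4}$$

We shall use the two bounds
$$\int\|f_i(\cdot,\beta_i\eta)\|_2^2\,d\eta\ll(HN)^{-d}(\log X)^k,\qquad\sup_\eta\|f_i(\cdot,\eta)\|_2^2\ll(\log X)^k.\tag{5}$$
The first follows from (3) and the disjointness of the arcs. The second follows from (3) and the large sieve [Hu]: if $\mu$ is supported on $|a|\ll N$ and the points $\theta^{(r)}\in\mathbb T$ are $1/N$-separated, then $\sum_r|\hat\mu(\theta^{(r)})|^2\ll N^d\|\mu\|_2^2$.

**Step 3: denominators that meet the coefficients.** The $\alpha_i$ are pairwise coprime. Consider the $\rho$ in (4) with nonzero component at a given prime $p\mid\alpha_1$. For large $X$ we have $p\nmid\beta_2$, so $\beta_2\rho$ also has nonzero $p$-component. In this part of (4) we may therefore replace $f_2$ by its restriction $f_2^{(p)}$ to such centres.

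Apply Lemma 4 for each $\eta$. Multiplication by $b_i$ on $\mathbb T_{\rm tor}$ is $O(1)$-to-one, so it increases $\ell^2$-norms by a bounded factor. By (5), Lemma 3 and Cauchy–Schwarz, the contribution in absolute value is
$$\ll\int\|f_1(\cdot,\beta_1\eta)\|_2\,\|f_2^{(p)}(\cdot,\beta_2\eta)\|_2\,\|f_3(\cdot,\beta_3\eta)\|_2\,d\eta\ll X^{-d/8}(\log X)^k(HN)^{-d}.$$
The same bound holds for each of the at most $3L$ primes dividing $\alpha_1\alpha_2\alpha_3$. So we may restrict (4) to $\rho\in T_0$, in the notation of Lemma 4.

**Step 4: intermediate arcs.** Each $\alpha_i$ acts as an automorphism of $T_0$. Put $Y=(\log X)^{4k+4}$. Suppose $\rho\in T_0$, and that $\operatorname{ord}\rho>Y^{d+1}$ or $|\eta|>Y^2/(HN)$. Then $\operatorname{ord}(\beta_1\rho)>Y^d$ or $|\beta_1\eta|>Y/N$.

By uniqueness of the representation on $\mathfrak M(R)$, either $f_1(\beta_1\rho,\beta_1\eta)=0$ or $\beta_1(\rho+\eta)\notin\mathfrak M(Y)$. Apply Lemma 2 to $f_1$. Apply Cauchy–Schwarz and (5) to $f_2$ and $f_3$, noting that each $\beta_i$ is $O(1)$-to-one on $T_0$. These pairs contribute $\ll Y^{-1/2}(\log X)^{2k+1}(HN)^{-d}$, which is negligible.

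**Step 5: the main term.** There remain the pairs with $q=\operatorname{ord}\rho\le Y^{d+1}$ and $|\eta|\le Y^2/(HN)$. For large $X$, all primes in $X\Omega$ are units modulo $q$. In particular every such $\rho$ lies in $T_0$.

Cut $\Omega$ into boxes whose side is a large negative power of $\log X$, and apply (2) to each of the $k$ prime factors. Up to an error smaller than any power of $1/\log X$, we may replace each pair $(p\bmod q,\ p/X)$ by a uniform element of $(\mathcal O/q)^\times$ and an independent variable with density $w_\nu$. This gives
$$\hat\mu_i(\beta_i\rho+\beta_i\eta)=c(b_i\rho)\,\hat W(N\beta_i\eta)+O_A((\log X)^{-A})\qquad\text{for all }A.$$
Here $c(\rho)$ is the average of $\psi(\varepsilon\rho)$ over invertible residues $\varepsilon$. It equals $\mu_F(\mathfrak q)/\varphi_F(\mathfrak q)$, where $\mathfrak q$ is the annihilator of $\rho$ and $\mu_F,\varphi_F$ are the Möbius and Euler functions of $F$.

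The remaining pairs have total measure $\ll(\log X)^{O(1)}(HN)^{-d}$, so the error term is negligible. Put
$$\mathfrak S(b)=\sum_{\rho\in\mathbb T_{\rm tor}}\prod_ic(b_i\rho).$$
This is an Euler product of finite sums. Its factor at $\mathfrak p\nmid b_1b_2b_3$ is $1-(\mathrm N\mathfrak p-1)^{-2}$, and the series converges absolutely. Also $\hat W$ decays rapidly, and $\beta_i/H$ stays in a compact subset of $F_{\mathbb R}^\times$. We may therefore complete both the sum and the integral, which gives the stated asymptotic.

It remains to see that every Euler factor is positive. For large $m$, the factor at $\mathfrak p$ is $\mathrm N\mathfrak p^m$ times the probability that uniform units $\varepsilon_i\in\mathcal O_{\mathfrak p}^\times$ satisfy $\sum b_i\varepsilon_i\equiv0\pmod{\mathfrak p^m}$. By local solubility, for $(\varepsilon_1,\varepsilon_2)$ in a fixed nonempty open set there is a unit $\varepsilon_3$ solving the equation exactly. Its whole class modulo $\mathfrak p^m$ solves the congruence. So the factor is positive. $\square$

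## 3. Proof of Theorem C

Call $(u,v)\in(F^\times)^2$ *admissible* if $u$ and $v$ are totally positive and, for every integer $r\ge1$ and every finite prime $\mathfrak p$, the equation $u^r\varepsilon_1+v^r\varepsilon_2=1$ has a solution in $\mathcal O_{\mathfrak p}^\times$.

**Proposition 5.** *Assume* (H). *If polynomials $P_j$ on $V\times V$ satisfy* (1), *then they all vanish at every admissible pair.*

To prove this, suppose some $P_j$ is nonzero at an admissible pair $(u_*,v_*)=(c_1/c_3,c_2/c_3)$, where $c_i\in\mathcal O$. Let $n\ge1$ bound the degrees of the $P_j$. We have no bounds on the values of the $P_j$, so we normalize them at each scale $X$ and pass to a limit.

### 3.1. Normalization and limit

Let $E_X$ be the real vector space with basis $\mathbf e_*$ and $\mathbf e_z$, for $z=(p_1,p_2,p_3)\in\mathcal P_1\times\mathcal P_2\times\mathcal P_3$. Give it the $\ell^1$-norm. Let $E_X^+$ be the set of nonnegative integer combinations of the basis. Define a monoid homomorphism $\gamma:E_X^+\to(F^\times)^2$ by
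$$\gamma(\mathbf e_*)=(u_*,v_*),\qquad\gamma(\mathbf e_z)=(p_1/p_3,\ p_2/p_3).$$

Define a linear map $\lambda_X:E_X\to F_{\mathbb R}^2$ as follows. Let $\lambda_X(\mathbf e_*)$ be a fixed logarithm of $(u_*,v_*)$, which exists by total positivity. Let $\lambda_X(\mathbf e_z)$ be the principal logarithm of $\gamma(\mathbf e_z)$. Then $\exp\circ\lambda_X=\gamma$ on $E_X^+$, and the operator norms of the $\lambda_X$ are bounded.

Each $P_j\circ\gamma$ extends to a polynomial of degree at most $n$ on $E_X$, and these are not all zero. Divide all of them by the largest absolute value of any of their coefficients, and call the results $P_{j,X}$. All coefficients now have absolute value at most $1$. Therefore, on any ball of fixed radius about $0$, the $P_{j,X}$ are bounded and Lipschitz uniformly in $X$.

Fix a nonprincipal ultrafilter on the integers $X$. In this section, "$\lim$", "$o(1)$" and "almost all $X$" refer to this ultrafilter. Let $\mathcal E^+$ be the monoid of bounded sequences $y=(y_X)$ with $y_X\in E_X^+$, and let $\mathcal E$ be its real span. On $\mathcal E$ define
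$$\|y\|=\lim\|y_X\|_1,\qquad\lambda(y)=\lim\lambda_X(y_X),\qquad\tilde P_j(y)=\lim P_{j,X}(y_X).$$
The $\tilde P_j$ are polynomials of degree at most $n$. They are Lipschitz on bounded sets for the seminorm $\|\cdot\|$. Moreover,
$$\text{some }\tilde P_j\text{ is nonzero.}\tag{6}$$
Indeed, for each $X$ some $P_{j,X}$ has a monomial with coefficient $\pm1$, and it involves at most $n$ basis vectors. The index $j$ and the exponents are the same for almost all $X$. On the span of the corresponding sequences of basis vectors, $\tilde P_j$ is given by a polynomial with a coefficient $\pm1$.

Put $\mathcal N=\ker\lambda$.

**Lemma 6.** (i) *Every $w\in F_{\mathbb R}^2$ equals $\lambda(y)$ for some $y\in\mathcal E^+$ with $\|y\|\ll1+|w|$.*

(ii) *The real span of $\mathcal N\cap\mathcal E^+$ is dense in $\mathcal N$.*

*Proof.* (i) By (2), the sets $\mathcal P_i/X$ become dense in $\Omega$. So every $w$ in a fixed neighbourhood of $0$ is the image of a sequence of basis vectors $\mathbf e_z$. Take integer multiples.

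(ii) Write $h\in\mathcal N$ as $h'-h''$, where $h'$ and $h''$ are nonnegative real combinations of elements of $\mathcal E^+$. By (i), we may add the same element of $\mathcal E^+$ to both so that both lie in $\mathcal N$. We may therefore assume $h=\sum r_iy_i$, a finite sum with $r_i\ge0$ and $y_i\in\mathcal E^+$.

For an integer $M\ge1$, the element $\sum\lfloor Mr_i\rfloor y_i$ differs from $Mh$ by $O_h(1)$. So its image under $\lambda$ is $O_h(1)$. By (i), we can add an element of $\mathcal E^+$ of norm $O_h(1)$ to obtain $h_M\in\mathcal N\cap\mathcal E^+$. Then $h_M/M\to h$. $\square$

By (i), we may fix a linear section $\iota:F_{\mathbb R}^2\to\mathcal E$ of $\lambda$.

### 3.2. Random solutions

Let $\mathbf z=(z_1,\dots,z_k)$ consist of $k$ independent samples from $\pi_\nu=\pi_{1,\nu}\times\pi_{2,\nu}\times\pi_{3,\nu}$. Put $[\mathbf z]=\mathbf e_{z_1}+\dots+\mathbf e_{z_k}$. For $y\in\mathbf e_*+\mathcal E^+$, let $\mathbb P_{y,X}$ be the law of $\mathbf z$ conditioned on the event
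$$\gamma(y_X+[\mathbf z])=(x,1-x)\quad\text{for some }x\in F.\tag{7}$$

**Lemma 7.** *Let $t\in U$. Let $y,y'\in\mathbf e_*+\mathcal E^+$ satisfy $\lambda(y)=\lambda(y')=\tau(t)$ and $\|y_X\|_1,\|y'_X\|_1\le L$. Fix $k\ge n+k_0(L+n)$ and $\nu\ge1$. Then $\mathbb P_{y,X}$ and $\mathbb P_{y',X}$ are defined for almost all $X$. Their marginals on any $n$ of the variables $z_1,\dots,z_k$ differ by $o(1)$ in total variation.*

*Proof.* For almost all $X$, the vector $y_X$ is $r\mathbf e_*$ plus a sum of $l$ vectors $\mathbf e_z$, with $r\ge1$ and $l\le L$ independent of $X$. Let $\alpha_i$ be the product of the $i$-th entries of these $l$ triples. Put $b=(c_1^r,c_2^r,-c_3^r)$ and $\beta_i=b_i\alpha_i$. By admissibility, $b$ is locally soluble.

We have $\gamma(y_X)=(-\beta_1/\beta_3,-\beta_2/\beta_3)$. So (7) is the event $\sum\beta_ia_i=0$ of Proposition 1. Since $\lim\gamma(y_X)=(t,1-t)$, we have $\lim\beta/X^l=a\cdot(t,1-t,-1)$ for some $a\in F_{\mathbb R}^\times$. The function $J_{k,\nu}$ is positive at this point, so (7) has positive probability for almost all $X$.

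Now prescribe $n$ of the variables, and let $\alpha_i'$ be the product of their $i$-th entries. The density of the marginal with respect to $\pi_\nu^{\otimes n}$ is the probability of (7) given these values, divided by the probability of (7). Apply Proposition 1 to the numerator with $(k-n,\,l+n)$ in place of $(k,l)$, and to the denominator with $(k,l)$. The powers of $X$, the factor $\mathfrak S(b)$ and the factor $(\mathrm Na)^{-1}$ cancel. The density is therefore
$$\frac{J_{k-n,\nu}\big(t\alpha_1'/X^n,\ (1-t)\alpha_2'/X^n,\ -\alpha_3'/X^n\big)}{J_{k,\nu}(t,\,1-t,\,-1)}+o(1),$$
uniformly in the prescribed values. The main term is the same for $y$ and $y'$. $\square$

### 3.3. The identity extends to the limit space

**Lemma 8.** *If $t\in U$, $y\in\mathcal E$ and $\lambda(y)=\tau(t)$, then $\sum_jg_j(t)\tilde P_j(y)=0$.*

*Proof.* Fix $t$. Put $G_X=\sum_jg_j(t)P_{j,X}$ and $G=\sum_jg_j(t)\tilde P_j$. By Lemma 6(i), choose $y_\emptyset\in\mathbf e_*+\mathcal E^+$ with $\lambda(y_\emptyset)=\tau(t)$. Suppose that the restriction of $G$ to $y_\emptyset+\mathcal N$ is nonzero, of degree $m\ge0$.

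For $h_1,\dots,h_m\in\mathcal N$, the $m$-th difference
$$\Delta G(y)=\sum_{I\subset\{1,\dots,m\}}(-1)^{m-|I|}\,G\Big(y+\sum_{i\in I}h_i\Big)$$
is constant on $y_\emptyset+\mathcal N$. This constant is a nonzero continuous multilinear function of the $h_i$. By Lemma 6(ii), we can choose the $h_i$ in $\mathcal N\cap\mathcal E^+$ so that its value $c$ is nonzero. Define $\Delta G_X$ in the same way, using the $h_{i,X}$.

Put $y_I=y_\emptyset+\sum_{i\in I}h_i$. Let the integer $L$ bound all the norms $\|y_{I,X}\|_1$, and fix $k=n+k_0(L+n)$. All these choices are independent of $\nu$. Let $\nu$ be large, and write $\mathbb E_I$ for expectation under $\mathbb P_{y_I,X}$. Every $\mathbf z$ in the support of $\pi_\nu^{\otimes k}$ satisfies
$$\|[\mathbf z]\|_1=k,\qquad|\lambda_X([\mathbf z])|\ll1/\nu .$$
Here and in (a) and (c) below, the implied constants are independent of $\nu$. We make three observations.

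(a) *Each $\mathbb E_I\,G_X(y_{I,X}+[\mathbf z])$ is small.* On the support of $\mathbb P_{y_I,X}$, the number $x$ in (7) satisfies $|x-t|\ll1/\nu$ for almost all $X$. So $x\in F\cap U$, and (1) gives
$$\sum_jg_j(x)P_{j,X}(y_{I,X}+[\mathbf z])=0.$$
The values of the $P_{j,X}$ here are uniformly bounded, and the $g_j$ are continuous. Hence
$$\big|\lim\mathbb E_I\,G_X(y_{I,X}+[\mathbf z])\big|\le\epsilon(\nu),$$
where $\epsilon(\nu)\to0$ as $\nu\to\infty$.

(b) *In* (a), *$\mathbb E_I$ may be replaced by $\mathbb E_\emptyset$.* Let $\nabla_e$ be the difference operator in the direction $e$. Since $\deg G_X\le n$,
$$G_X(y_{I,X}+[\mathbf z])=\sum_{\substack{S\subset\{1,\dots,k\}\\|S|\le n}}\Big(\prod_{s\in S}\nabla_{\mathbf e_{z_s}}\Big)G_X(y_{I,X}).$$
Each term is bounded uniformly in $X$ and depends on at most $n$ of the variables. So Lemma 7 applies.

Taking the alternating sum over $I$, we obtain from (a) and (b)
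$$\big|\lim\mathbb E_\emptyset\,\Delta G_X(y_{\emptyset,X}+[\mathbf z])\big|\le2^m\epsilon(\nu).\tag{8}$$

(c) *The integrand in* (8) *is uniformly close to $c$.* For each $X$, choose $\mathbf z_X$ in the support of $\pi_\nu^{\otimes k}$ to maximize $|\Delta G_X(y_{\emptyset,X}+[\mathbf z_X])-c|$. The sequence $e=([\mathbf z_X])$ lies in $\mathcal E^+$. It has distance $\ll1/\nu$ from $e-\iota\lambda(e)\in\mathcal N$. Since $\Delta G=c$ on $y_\emptyset+\mathcal N$, the Lipschitz property gives
$$\lim\max_{\mathbf z}\big|\Delta G_X(y_{\emptyset,X}+[\mathbf z])-c\big|=|\Delta G(y_\emptyset+e)-c|\ll1/\nu.$$

Combining this with (8) gives $|c|\le2^m\epsilon(\nu)+O(1/\nu)$. Letting $\nu\to\infty$ gives $c=0$, a contradiction. $\square$

*Proof of Proposition 5.* Fix $h\in\mathcal N$. The functions $Q_j(w)=\tilde P_j(h+\iota w)$ are polynomials on the real vector space $F_{\mathbb R}^2$. By Lemma 8, $\sum_jg_j(t)Q_j(\tau(t))=0$ on $U$. By (H), all $Q_j$ vanish. Since $\mathcal E=\mathcal N+\iota(F_{\mathbb R}^2)$, all $\tilde P_j$ vanish. This contradicts (6). $\square$

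### 3.4. End of the proof of Theorem C

Let $S$ be a finite set of primes containing those above $2$, and put $V_S=\mathcal O_S^\times\otimes\mathbb Q$. It suffices to show that each $P=P_j$ vanishes on $V_S\times V_S$. The valuations $\mathrm{val}_{\mathfrak p}$ give a surjection $V_S\to\mathbb Q^S$. For $T\subset S$, let $A_T\subset V_S\times V_S$ be the subspace defined by
$$\mathrm{val}_{\mathfrak p}v=\mathrm{val}_{\mathfrak p}u\quad(\mathfrak p\in T),\qquad\mathrm{val}_{\mathfrak p}v=0\quad(\mathfrak p\in S\setminus T).$$

Consider pairs of totally positive $S$-units in $A_T$ with $\mathrm{val}_{\mathfrak p}u<0$ on $T$ and $\mathrm{val}_{\mathfrak p}u>0$ on $S\setminus T$. These pairs are admissible:

- For $\mathfrak p\in S$, take $\varepsilon_1=1$ and $\varepsilon_2=(1-u^r)/v^r$.
- For $\mathfrak p\notin S$, both $u$ and $v$ are units. The residue field has at least three elements, so $1$ is a sum of two units.

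They give the points of a full lattice in $A_T$ that lie in a nonempty open cone, so they are Zariski dense in $A_T$. By Proposition 5, $P$ vanishes on every $A_T$.

Fix $u\in V_S$ with $\mathrm{val}_{\mathfrak p}u\ne0$ for all $\mathfrak p\in S$. As $T$ varies, the elements $v$ with $(u,v)\in A_T$ affinely span $V_S$. Since $P(u,\cdot)$ is affine, it vanishes on $V_S$. Such $u$ are Zariski dense in $V_S$, so $P=0$ on $V_S\times V_S$. $\square$

## 4. Proofs of Theorems A and B

### 4.1. Known facts

We use the following standard results. They are surveyed in [Du, §§1–4].

**(M1)** ([DG], using [Bo].) The Lie coalgebra $\mathcal C$ is cofree, and $\mathcal C_1=V$. The weight $n$ part of its Chevalley–Eilenberg complex $\Lambda^\bullet\mathcal C$ computes $H^*(F,\mathbb Q(n))$. In particular $\ker(\delta|_{\mathcal C_n})=K_{2n-1}(F)_{\mathbb Q}$.

**(M2)** ([BD], [G4].) For $x\in F\setminus\{0,1\}$, the motivic polylogarithms $\{x\}_n\in\mathcal C_n$ satisfy
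$$\delta\{x\}_2=x\wedge(1-x),\qquad\delta\{x\}_n=\{x\}_{n-1}\wedge x\quad(n\ge3).$$

**(M3)** ([BD].) For each embedding $\sigma$ and each $n\ge2$, the real period of the Hodge realization is a linear map $\mathrm{per}_\sigma:\mathcal C_n\to\mathbb R$. Suitably normalized, it sends $\{x\}_n$ to $\mathcal L_n(\sigma x)$. On $K_{2n-1}(F)_{\mathbb Q}$ it is a nonzero rational multiple of the $\sigma$-component of Borel's regulator, normalized as in [Du].

**(M4)** (Borel [Bo].) For $n\ge2$, the map $(\mathrm{per}_\sigma)_{\sigma\in\Sigma_n}:K_{2n-1}(F)\otimes\mathbb R\to\mathbb R^{\Sigma_n}$ is an isomorphism. Its determinant on a rational basis lies in $\mathbb Q^\times\,\pi^{-n(d-d_n)}|D_F|^{1/2}\zeta_F(n)$.

### 4.2. Polylogarithms satisfy (H)

**Lemma 9.** *For every $n$, the family consisting of the constant $1$ and the functions $t\mapsto\mathcal L_m(\sigma t)$, for $2\le m\le n$ and $\sigma\in\Sigma_m$, satisfies* (H).

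*Proof.* The functions $\log z,\mathrm{Li}_1(z),\dots,\mathrm{Li}_n(z)$ are algebraically independent over $\mathbb C$, being the iterated integrals attached to distinct Lyndon words [MPH].

The $d$ coordinates $z_\sigma=\sigma t$ identify $F_{\mathbb R}\otimes\mathbb C$ with $\mathbb C^d$. A relation as in (H) extends analytically to independent complex variables $z_\sigma$ near $1/2$. There, all the functions $\log z_\sigma$ and $\mathrm{Li}_m(z_\sigma)$ are algebraically independent.

The coefficients $Q_j\circ\tau$ become polynomials in the $\log z_\sigma$ and the $\mathrm{Li}_1(z_\sigma)$. The function $\mathcal L_m(\sigma t)$ becomes a nonzero multiple of
$$\mathrm{Li}_m(z_\sigma)+(-1)^{m-1}\mathrm{Li}_m(z_{\bar\sigma}),$$
plus a polynomial in logarithms and polylogarithms of lower order. The displayed expressions, for $\sigma\in\Sigma_m$, are nonzero and involve disjoint sets of variables. By descending induction on $m$, the coefficient of each $\mathcal L_m(\sigma t)$ is zero. Then so is the coefficient of $1$. $\square$

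### 4.3. The spanning theorem

For $n\ge2$ put $\mathcal H_n=\ker(\bar\delta|_{\mathcal C_n})$, and let $\mathcal H=\bigoplus_n\mathcal H_n$. The space $\mathcal H_n$ contains both $\mathcal B_n$ and $K_{2n-1}(F)_{\mathbb Q}$.

**Proposition 10.** *For every $M\ge2$, the vectors $(\{x\}_2,\dots,\{x\}_M)$, for $x\in F\cap U$, span $\mathcal H_2\oplus\dots\oplus\mathcal H_M$ over $\mathbb Q$.*

*Proof.* We first construct a complete set of invariants of an element of $\mathcal H_n$. Write $S^rV\subset V^{\otimes r}$ for the symmetric tensors. This space is spanned by the tensors $u^{\otimes r}$.

For $n\ge3$ and $\xi\in\mathcal H_n$, we have $\delta\xi=\sum\xi_i\wedge v_i$ with $\xi_i\in\mathcal C_{n-1}$ and $v_i\in V$. Put $D\xi=\sum\xi_i\otimes v_i$. The co-Jacobi identity says that $\sum\delta\xi_i\wedge v_i=0$. Its components give three facts:

- $D\xi\in\mathcal H_{n-1}\otimes V$, so $D$ can be iterated on the first factor.
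- If $n\ge4$, then $D^2\xi\in\mathcal H_{n-2}\otimes S^2V$.
- If $n=3$, then $(\delta\otimes1)D\xi\in\Lambda^2V\otimes V$ maps to zero in $\Lambda^3V$.

It follows that $D^{n-m}\xi\in\mathcal H_m\otimes S^{n-m}V$ for $2\le m\le n$. It also follows that $(\delta\otimes1)D^{n-2}\xi$ lies in
$$Z_n=\ker\big(\Lambda^2V\otimes S^{n-2}V\to\Lambda^3V\otimes S^{n-3}V\big),$$
where $Z_2=\Lambda^2V$. By exactness of the Koszul complex, $Z_n$ is the image of $V\otimes S^{n-1}V$. So it is spanned by the tensors $(u\wedge v)\otimes u^{\otimes(n-2)}$.

Define a real-linear map
$$\Theta_n:\mathcal H_n\otimes\mathbb R\longrightarrow\Big(Z_n\oplus\bigoplus_{m=2}^n\bigoplus_{\sigma\in\Sigma_m}S^{n-m}V\Big)\otimes\mathbb R$$
with components $(\delta\otimes1)D^{n-2}$ and $(\mathrm{per}_\sigma\otimes1)D^{n-m}$.

This map is injective. Indeed, suppose $\Theta_n\xi=0$. We show by induction on $m$ that $D^{n-m}\xi=0$. We have $(\delta\otimes1)D^{n-m}\xi=0$, by assumption if $m=2$ and by the induction hypothesis if $m>2$. By (M1), $D^{n-m}\xi$ lies in $K_{2m-1}(F)\otimes\mathbb R\otimes S^{n-m}V$. Its periods vanish, so it is zero by (M4). The case $m=n$ gives $\xi=0$.

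Now let $\phi=(\phi_n)$ be a real-linear functional on $\bigoplus_{n=2}^M\mathcal H_n\otimes\mathbb R$ that kills all the vectors in the statement. It suffices to show $\phi=0$. By injectivity, each $\phi_n$ is the composite of $\Theta_n$ with a linear functional. Call its components $\Phi_n:Z_n\to\mathbb R$ and $\Phi_{n,m,\sigma}:S^{n-m}V\to\mathbb R$. Define polynomials
$$P_0(u,v)=\sum_{n=2}^M\Phi_n\big((u\wedge v)\otimes u^{\otimes(n-2)}\big),\qquad P_{m,\sigma}(u)=\sum_{n=m}^M\Phi_{n,m,\sigma}\big(u^{\otimes(n-m)}\big).$$
By (M2) and (M3), the assumption on $\phi$ reads
$$P_0(x,1-x)+\sum_{m=2}^M\sum_{\sigma\in\Sigma_m}\mathcal L_m(\sigma x)\,P_{m,\sigma}(x)=0\qquad(x\in F\cap U).$$

By Lemma 9 and Theorem C, all these polynomials vanish. So do their homogeneous components. The tensors on which $\Phi_n$ and $\Phi_{n,m,\sigma}$ are evaluated span $Z_n$ and $S^{n-m}V$ respectively. Hence all these functionals vanish, and $\phi=0$. $\square$

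In particular,
$$\mathcal B_n=\mathcal H_n\supset K_{2n-1}(F)_{\mathbb Q}\qquad\text{for all }n\ge2.\tag{9}$$

### 4.4. Proof of Theorem A

Let $\ell_n:\mathcal F\to\mathcal C_n$ send $[x]$ to $\{x\}_n$. We claim that
$$\mathcal A_n=\ell_n^{-1}\big(K_{2n-1}(F)_{\mathbb Q}\big),\qquad\mathcal R_n=\ker\ell_n.$$
We argue by induction on $n$. The first equality follows from (M1), (M2) and, if $n\ge3$, the second equality for $n-1$. The second equality then follows from the first by (M3) and (M4).

Thus $\ell_n$ induces the injection $\mathcal A_n/\mathcal R_n\to K_{2n-1}(F)_{\mathbb Q}$ of §1.1. By Proposition 10, the image of $\ell_n$ contains $K_{2n-1}(F)_{\mathbb Q}$, so this injection is surjective. Lift a basis of $K_{2n-1}(F)_{\mathbb Q}$ to elements $\xi_j\in\mathcal A_n$. Then (M3) and (M4) give the formula for $\zeta_F(n)$. $\square$

### 4.5. Proof of Theorem B

**Part 1.** The statement about $H^1$ is (9). By (M1), $\mathcal C$ is a filtered union of cofree Lie coalgebras with finite-dimensional graded pieces. For each of these, the graded dual of the quotient by the weight one part is a subalgebra of a free Lie algebra. It is free by the Shirshov–Witt theorem, so it has no cohomology in degrees $\ge2$. Passing to the union gives the claim.

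**Part 2.** We follow the reduction to depth one in [CGRR, §3], with Proposition 10 in place of the distribution relations. For any Lie coalgebra, the iterated cobracket gives an injection
$$\bar\delta^{[k-1]}:\ \ker\bar\delta^{[k]}/\ker\bar\delta^{[k-1]}\hookrightarrow\mathrm{coLie}_k(\ker\bar\delta).\tag{10}$$
This is dual to the fact that the $k$-th lower central quotient of a Lie algebra is spanned by brackets of $k$ elements of its abelianization. Here $\ker\bar\delta=\mathcal H$, and we regard $\mathrm{coLie}_k(\mathcal H)$ as a quotient of $\mathcal H^{\otimes k}$.

We use two consequences of Goncharov's coproduct formula [G4], both recorded in [CGRR, §3]. The first is $\mathcal D_k\subset\ker\bar\delta^{[k]}$. The second is that, for the weight $n$ element $\mathrm{Li}_{n-k;1,\dots,1}(x_1,\dots,x_k)\in\mathcal D_k$,
$$\bar\delta^{[k-1]}\,\mathrm{Li}_{n-k;1,\dots,1}(x_1,\dots,x_k)=\sum_{\substack{n_1+\dots+n_k=n\\n_i\ge2}}\{x_1\}_{n_1}\otimes\dots\otimes\{x_k\}_{n_k}.\tag{11}$$
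The choice of sign conventions in (11) does not affect the argument.

Let $\eta_i\in\mathcal H_{m_i}$ for $1\le i\le k$, and put $n=\sum m_i$. By Proposition 10, there are $\xi_i\in\mathcal F$ with $\ell_{m_i}(\xi_i)=\eta_i$ and $\ell_m(\xi_i)=0$ for all other $m$ with $2\le m\le n$. Substitute the $\xi_i$ multilinearly for the $x_i$ in (11). This gives an element of $\mathcal D_k$ with image $\eta_1\otimes\dots\otimes\eta_k$.

So $\mathcal D_k$ maps onto $\mathrm{coLie}_k(\mathcal H)$. Hence (10) is bijective, and $\ker\bar\delta^{[k]}=\mathcal D_k+\ker\bar\delta^{[k-1]}$. Part 2 follows by induction on $k$, starting from (9).

**Part 3.** The complex in question is the weight $n$ part of the subcomplex $(\mathbb Q\oplus\mathcal B)\otimes\Lambda^\bullet V$ of $\Lambda^\bullet\mathcal C$. Filter both complexes by the number of factors from $V$. In each weight the filtration is finite. On the associated graded complexes, the inclusion is
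$$(\mathbb Q\oplus\mathcal B,\,0)\otimes\Lambda^\bullet V\longrightarrow(\Lambda^\bullet\mathcal C_{\ge2},\,\bar\delta)\otimes\Lambda^\bullet V.$$
This is a quasi-isomorphism by Part 1. So the inclusion itself is a quasi-isomorphism, and (M1) completes the proof. $\square$
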